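\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\no}{\noindent}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathbb A}
\def\PP{\mathbb P}
\def\OO{\mathcal O}

\title{Hilbert's seventeenth problem and double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Artin's solution [A] of Hilbert's seventeenth problem says that a non-negative polynomial in $n$ variables over a real closed field $R$ is a sum of squares of rational functions. It does not say how many squares are needed. The least number which always suffices is the \emph{Pythagoras number} of $R(x_1,\ldots ,x_n)$. In general the Pythagoras number $p(K)$ of a field $K$ is the least $k$ such that every sum of squares in $K$ is a sum of $k$ squares.

\bigskip

Three classical theorems bear on the value of $p(R(x_1,\ldots ,x_n))$:

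\begin{enumerate}
\item[(1)] it is at least $n+1$, by Cassels [C],

\item[(2)] it is at most $2^n$, by Pfister [P1],

\item[(3)] it is at least $n+2$ when $n\geq 2$, by Cassels, Ellison and Pfister [CEP].
\end{enumerate}

\no The third of these is really a theorem about two variables, each further variable contributing one square by the method of [C]. Whether more than $n+2$ squares are ever needed is an old question (see [P2], Chapter 7, and [B1]), and we know of no better lower bound in the literature. Its first case asks whether five squares always suffice in three variables.

\bigskip

We shall show that the bound $n+2$ is not sharp for any $n\geq 3$, by proving that
\begin{equation}
p(R(x_1,\ldots ,x_n))\geq 2n. \tag{1.1}
\end{equation}
The polynomials which need $2n$ squares are explicit and have integer coefficients. For instance, if we put $r=1+y^2+z^2$, then
\begin{equation}
t^3\bigl(t(t-y^4)^2-z^{10}\bigr)^2+2r^3(t^2+r^2)^5 \tag{1.2}
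\end{equation}
is positive on $R^3$ but \emph{is not a sum of five squares in} $R(t,y,z)$. We do not improve Pfister's upper bound, so the exact value of the Pythagoras number is not determined here.

\bigskip

The proof concerns the complex curves on the double cover $w^2=f$, where $f$ is the given polynomial, made homogeneous on a compactification $X$ of affine space. In Section 2 we show that an expression for $f$ as a sum of $2n-1$ squares produces a curve of odd degree on the cover, provided that a certain intersection number on $X$ is odd. In Section 3 we choose $X$. It is a $\PP^1$-bundle over $\PP^{n-1}$, and it has one very simple double cover on which all curves have even degree, the degree being measured against a section of the bundle. In Section 4 this evenness is passed on to a dense family of double covers by reduction mod 2. Section 5 exhibits a positive member of the family, and so proves (1.1).

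\bigskip

In Section 6 we extend the bound to every formally real function field of transcendence degree $n$ over $R$. For these fields Grimm [G] proved the bound $n+1$, over an arbitrary real base field. We also draw consequences for power series and for levels. In Section 7 we explain why the obstruction is invisible to topology and to Hodge theory when $n\geq 3$.

\bigskip

The nearest precedent is Colliot-Th\'el\`ene's proof [CT] of the case $n=2$, which controls the curves on a double plane by the Noether-Lefschetz theorem. (The original proof in [CEP] uses descent on an elliptic curve.) In higher dimensions Benoist [B1] has related sums of $2^n-1$ squares to the cohomology of the double cover. The idea of restricting the degrees of all curves on a variety by making it degenerate to a non-normal one is Koll\'ar's [Ko]. It was carried out by reduction modulo a prime by Hassett and Tschinkel and by Totaro (see [T]). The iterated norm form in Section 4 is a version of a device of Lang [Ln].

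\section{Sums of squares and split curves}

Throughout the paper $R$ is a real closed field, $\bar R=R(i)$ is its algebraic closure, and $n\geq 2$. A \emph{curve} is an integral closed subscheme of dimension one. We use intersection numbers of Cartier divisors as in Chapter 2 of [F], and we write line bundles additively when they occur in such numbers.

\bigskip

Let $L$ be a line bundle on a projective variety over an algebraically closed field, and let $f$ be a section of $L^2$. We say that a curve $C$ \emph{splits} $f$ if
\[
f|_C=\sigma^2
\]
for some rational section $\sigma$ of $L|_C$. We allow $\sigma =0$, so that a curve on which $f$ vanishes splits $f$.

\bigskip

The connection with sums of squares comes from the identity
\[
z_1^2+\ldots +z_{2n-1}^2=\sum_{j=1}^{n-1}(z_{2j-1}+iz_{2j})(z_{2j-1}-iz_{2j})+z_{2n-1}^2 .
\]
This shows that $n-1$ complex linear conditions reduce a sum of $2n-1$ squares to a single square, and on a variety of dimension $n$ these conditions should cut out a curve. Because we are dealing with rational functions we have no control over the denominators, and hence none over the degree of the curve. But we do control its parity.

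\bigskip

\no{\bf Proposition (2.1)} \ {\it Let $X$ be a geometrically integral projective variety of dimension $n$ over $R$. Let $L$ be a line bundle and $D$ a Cartier divisor on $X$ such that $D\cdot L^{n-1}$ is odd. Let $f$ be a non-zero section of $L^2$ which vanishes at no point of $X(R)$. If $f$ is a sum of $2n-1$ squares of rational sections of $L$, then there is a curve $C$ in $X_{\bar R}$ which splits $f$ and for which $D\cdot C$ is odd.}

\bigskip

\no{\bf Proof} \ Write $f=\varphi_1^2+\ldots +\varphi_{2n-1}^2$. The $\varphi_j$ are not all zero, so they define a rational map from $X$ to $\PP^{2n-2}$. Let $\tilde X$ be the normalization of the closure of its graph, with projections
\[
\rho :\tilde X\to X,\qquad \varphi :\tilde X\to \PP^{2n-2}.
\]
The map $\rho$ is birational. We keep the symbols $L$, $D$, $f$ for the pull-backs to $\tilde X$; the number $D\cdot L^{n-1}$ is unchanged. The bundle $M=\varphi^*\OO (1)$ has sections $g_1,\ldots ,g_{2n-1}$, the pull-backs of the coordinates, which have no common zero. We have $\varphi_j=g_j/h$ for a non-zero rational section $h$ of $M\otimes L^{-1}$, and so
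\begin{equation}
h^2f=g_1^2+\ldots +g_{2n-1}^2 . \tag{2.2}
\end{equation}

We begin by showing that $D\cdot M^{n-1}$ is odd. At a point of $\tilde X(R)$ neither $f$ nor the right-hand side of (2.2) vanishes. So, when the bundles are trivialized near the point, $h^2$ is a unit of the local ring. This ring is integrally closed, and therefore $h$ is a unit too. Thus the support of the divisor $E$ of $h$ has no $R$-points. Now
\[
D\cdot M^{n-1}-D\cdot L^{n-1}=\sum_{a=0}^{n-2}D\cdot M^a\cdot L^{n-2-a}\cdot E,
\]
and each term on the right is the degree over $R$ of a zero-cycle on the support of $E$. Every closed point of this support has residue field $\bar R$, so each term is even. Hence
\begin{equation}
D\cdot M^{n-1}\equiv D\cdot L^{n-1}\equiv 1 \pmod 2 . \tag{2.3}
\end{equation}

For the rest of the proof we work over $\bar R$. Choose a dense open set $U$ of $\tilde X_{\bar R}$ which is disjoint from the support of $E$, and which $\rho$ maps isomorphically on to an open set of $X_{\bar R}$. Its complement $Z$ has dimension at most $n-1$.

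Let $q=z_1^2+\ldots +z_{2n-1}^2$. The connected group $SO(q)$ has two orbits on $\PP^{2n-2}$, the quadric $q=0$ and its complement. Let $\Lambda$ be the linear subspace
\[
z_1+iz_2=z_3+iz_4=\ldots =z_{2n-3}+iz_{2n-2}=0,
\]
which has dimension $n-1$. On $\Lambda$ we have $q=z_{2n-1}^2$, so $\Lambda$ meets the quadric in a set of dimension $n-2$. The quadric has dimension $2n-3$, and thus $\Lambda$ meets \emph{each} of the two orbits in codimension $n-1$.

We now use Kleiman's theorem on general translates ([Kl], Theorem 2(i)). Suppose that a connected algebraic group acts transitively on a variety $O$, that $T\subset O$ is a subvariety of codimension $c$, and that $V\to O$ is a morphism of varieties. The theorem asserts that the inverse image in $V$ of a general translate of $T$ is empty or has dimension $\dim V-c$. We apply it, for each of the two orbits $O$, to the irreducible components of $\varphi^{-1}(O)$ and of $Z\cap \varphi^{-1}(O)$. This gives a translate $\Lambda'$ of $\Lambda$ such that
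\begin{equation}
\dim \varphi^{-1}(\Lambda')\leq 1,\qquad \dim \bigl(Z\cap \varphi^{-1}(\Lambda')\bigr)\leq 0 . \tag{2.4}
\end{equation}

The set $\varphi^{-1}(\Lambda')$ is the common zero set of $n-1$ sections of $M$, so the class $M^{n-1}$ is represented by a one-cycle supported on it. By (2.3) it contains a curve $\tilde C$ with $D\cdot \tilde C$ odd. By (2.4) this curve meets $U$. Hence $\rho$ maps it birationally on to a curve $C$ in $X_{\bar R}$, and $D\cdot C$ is odd by the projection formula.

Finally, the restriction of $q$ to $\Lambda'$ is the square of a linear form $\ell$. The section $h$ is regular and non-zero at the generic point of $\tilde C$, so (2.2) gives
\[
f=\bigl(\ell (g_1,\ldots ,g_{2n-1})/h\bigr)^2
\]
on $\tilde C$. Therefore $C$ splits $f$. $\Box$

\bigskip

The argument stops at $2n-1$ squares. With $2n$ squares it takes $n$ linear conditions to reduce the rank of $q$ to one, and these leave only a finite set of points.

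\section{A projective bundle}

To use Proposition (2.1) we need a variety $X$ and a section $f$ for which every split curve has \emph{even} degree. We shall take $X$ to be the projective bundle of $\OO \oplus \OO (2)$ over $\PP^{n-1}$. It is smooth and projective over $\Z$, and it is the quotient of $(\A^n-0)\times (\A^2-0)$ by the action
\begin{equation}
(\lambda ,\mu )\cdot (x_1,\ldots ,x_n;u,v)=(\lambda x_1,\ldots ,\lambda x_n;\lambda^2\mu u,\mu v) \tag{3.1}
\end{equation}
of the split torus of rank two. Accordingly we give the variables the bidegrees
\[
\deg x_j=(1,0),\qquad \deg u=(2,1),\qquad \deg v=(0,1),
\]
and a polynomial of bidegree $(a,b)$ is a section of a line bundle $\OO (a,b)$ on $X$. The sections $x_1,\ldots ,x_n$ have no common zero, and neither have $u$ and $v$. A point of $X$ with values in a field has homogeneous coordinates in that field.

The open set where $x_1v\neq 0$ is an affine space of dimension $n$. On it we can take $x_1=v=1$, and use $t=u$ and $x_2,\ldots ,x_n$ as coordinates.

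\bigskip

Let $D$ be the divisor $v=0$, whose line bundle is $\OO (0,1)$. It projects isomorphically on to $\PP^{n-1}$. The section $u$ trivializes $\OO (2,1)$ along $D$, and so
\begin{equation}
\OO (a,b)|_D\cong \OO_{\PP^{n-1}}(a-2b). \tag{3.2}
\end{equation}
In particular
\begin{equation}
D\cdot \OO (a,b)^{n-1}=(a-2b)^{n-1}. \tag{3.3}
\end{equation}

The product $uv$ is a section of $\OO (1,1)^2$. The double cover which it defines is branched along two disjoint divisors, one of them being $D$, and this has the following consequence.

\bigskip

\no{\bf Lemma (3.4)} \ {\it Over an algebraically closed field of any characteristic, let $C$ be a curve in $X$ which splits $uv$. Then $D\cdot C$ is even.}

\bigskip

\no{\bf Proof} \ If $u$ vanishes identically on $C$, then $C$ is disjoint from $D$, and $D\cdot C=0$. If $v$ vanishes identically on $C$, then $C$ lies in $D\cong \PP^{n-1}$, and $D\cdot C=-2\deg C$ by (3.2).

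In the remaining case $uv=\sigma^2$ on $C$ with $\sigma \neq 0$. On the normalization of $C$ we then have
\[
{\rm div}(u)+{\rm div}(v)=2\,{\rm div}(\sigma ).
\]
The two divisors on the left have disjoint supports, so every coefficient of ${\rm div}(v)$ is even. The degree of ${\rm div}(v)$ is $D\cdot C$. $\Box$

\bigskip

By (3.3) we have $D\cdot \OO (1,1)^{n-1}=\pm 1$, so the section $uv$ has both of the parity properties that we want. But it changes sign on $X(R)$, and in fact every section of $\OO (1,1)^2$ vanishes on $D$. We must therefore pass to a more ample bundle without losing either property.

\section{Reduction mod 2}

If we multiply $uv$ by the square of a section $Q$ then the only new split curves are those on which $Q$ vanishes. So we look for a $Q$ which vanishes only on curves that split $uv$ already. Define polynomials $Q_1,\ldots ,Q_n$ by
\begin{equation}
Q_1=ux_1,\qquad Q_{j+1}=Q_j^2-uvB_j^2, \tag{4.1}
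\end{equation}
where
\[
B_j=v^{2^{j-1}-1}\,x_{j+1}^{3\cdot 2^{j-1}-1}\qquad (1\leq j\leq n-1).
\]
The term $uvB_j^2$ has bidegree $(3\cdot 2^j,2^j)$. It follows by induction that $Q_j$ is homogeneous of bidegree $(3\cdot 2^{j-1},2^{j-1})$. Put
\begin{equation}
d=3\cdot 2^{n-1}+1,\qquad m=2^{n-1}+1,\qquad e=d-2m=2^{n-1}-1, \tag{4.2}
\end{equation}
and from now on let $L=\OO (d,m)$. Then
\[
f_0=uv\,Q_n^2
\]
is a section of $L^2$ defined over $\Z$. As $n\geq 2$, the integer $e$ is odd and positive, and (3.3) gives
\begin{equation}
D\cdot L^{n-1}=e^{n-1}\equiv 1 \pmod 2 . \tag{4.3}
\end{equation}

\bigskip

\no{\bf Lemma (4.4)} \ {\it Over an algebraically closed field of any characteristic, let $C$ be a curve in $X$ which splits $f_0$. Then $D\cdot C$ is even.}

\bigskip

\no{\bf Proof} \ By Lemma (3.4) it is enough to show that $C$ splits $uv$. Suppose that it does not. Then in particular neither $u$ nor $v$ vanishes identically on $C$.

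If $Q_{j+1}$ vanishes identically on $C$ then so does $B_j$, for otherwise (4.1) would give $uv=(Q_j/B_j)^2$ on $C$. Hence $x_{j+1}$ and $Q_j$ both vanish identically on $C$. So if $Q_n$ vanished on $C$ we should find successively that $x_n,x_{n-1},\ldots ,x_2$ vanish on $C$, and finally, from $Q_1=ux_1$, that $x_1$ does. This is impossible, because the $x_j$ have no common zero.

Thus $Q_n|_C\neq 0$. But now the equation $f_0=\sigma^2$ on $C$ gives $uv=(\sigma /Q_n)^2$, which is a contradiction. $\Box$

\bigskip

The conclusion of the lemma is inherited by any section which specializes to $f_0$. Let $\Z_{(2)}$ denote the ring of rational numbers with odd denominator.

\bigskip

\no{\bf Proposition (4.5)} \ {\it Let $f$ be a polynomial of bidegree $(2d,2m)$, with coefficients in $\Z_{(2)}$, such that $f\equiv f_0 \pmod 2$. Let $\Omega$ be an algebraically closed field of characteristic zero. Then $D\cdot C$ is even for every curve $C$ in $X_\Omega$ which splits $f$.}

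\bigskip

\no{\bf Proof} \ Over $\Z_{(2)}$ we form the double cover
\[
\pi :Y={\rm Spec}(\OO_X\oplus L^{-1})\longrightarrow X
\]
given by $w^2=f$, where $w$ is the tautological section of $\pi^*L$. The map $\pi$ is finite, so $Y$ is projective over $\Z_{(2)}$. If $f=\sigma^2$ on $C$, then setting $w=\sigma$ lifts a dense open subset of $C$ to $Y_\Omega$. The closure of the lift is a curve $C'$ which maps birationally to $C$, and so $\pi^*D\cdot C'=D\cdot C$.

The curve $C'$ is defined over a finitely generated subfield $k$ of $\Omega$. This is a finite extension of a field of rational functions over $\Q$. So the 2-adic valuation extends to a discrete valuation of $k$: we take the Gauss valuation on the rational functions, and then any extension of it to $k$. Let $S$ be the valuation ring, and let $\kappa$ be an algebraic closure of its residue field. It has characteristic 2.

The closure of $C'$ in $Y_S$ is flat and projective over $S$, and the degree of a line bundle is constant in a flat projective family of one-dimensional schemes. Its fibre over $\kappa$ therefore gives a one-cycle $\sum a_j\Gamma_j$ on $Y_\kappa$ with
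\begin{equation}
D\cdot C=\sum a_j\,(\pi^*D\cdot \Gamma_j)=\sum a_j\,\delta_j\,(D\cdot C_j). \tag{4.6}
\end{equation}
Here $C_j$ is the curve $\pi (\Gamma_j)$ in $X_\kappa$, and $\delta_j$ is the degree of $\Gamma_j$ over $C_j$.

Over $\kappa$ the equation of the cover is $w^2=f_0$. When $L$ is trivialized at the generic point of $C_j$, the function field of $\Gamma_j$ is generated over that of $C_j$ by $w$. So $\delta_j$ is 1 or 2. If $\delta_j=1$ then $w$ is a rational section of $L$ on $C_j$, so that $C_j$ splits $f_0$, and $D\cdot C_j$ is even by Lemma (4.4). In both cases the corresponding term of (4.6) is even. $\Box$

\section{The positive polynomial}

A congruence mod 2 places no restriction on the real size of the coefficients, so we are free to make $f$ positive. Put $r=x_1^2+\ldots +x_n^2$, and define
\begin{equation}
f=uv\,Q_n^2+2\,r^e\,(u^2+r^2v^2)^m . \tag{5.1}
\end{equation}
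The second term has bidegree $(2e+4m,2m)=(2d,2m)$, like the first.

\bigskip

\no{\bf Lemma (5.2)} \ {\it The polynomial $f$ is positive at every point of $(R^n-0)\times (R^2-0)$.}

\bigskip

\no{\bf Proof} \ The action (3.1) multiplies $f$ by the square $\lambda^{2d}\mu^{2m}$, so we may assume that $r=1$ and $u^2+v^2=1$. The second term of (5.1) is then equal to 2. All the coordinates have absolute value at most 1, so $|uv|\leq 1$ and $B_j^2\leq x_{j+1}^2$.

Let $s_j=x_1^2+\ldots +x_j^2$. We claim that $Q_j^2\leq s_j$ for all $j$. This is clear for $j=1$. If it holds for $j$, then (4.1) gives
\[
|Q_{j+1}|\leq Q_j^2+B_j^2\leq s_{j+1}\leq 1,
\]
and so $Q_{j+1}^2\leq |Q_{j+1}|\leq s_{j+1}$. In particular $|uvQ_n^2|\leq 1$, and therefore $f\geq 1$. $\Box$

\bigskip

Let $F_n\in \Z [t,x_2,\ldots ,x_n]$ be the polynomial obtained from $f$ by putting $x_1=v=1$ and $u=t$. For $n=3$ it is (1.2), with $y=x_2$ and $z=x_3$. We can now prove our main result.

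\bigskip

\no{\bf Theorem (5.3)} \ {\it For every $n\geq 2$ and every real closed field $R$, the polynomial $F_n$ is positive on $R^n$, and it is not a sum of $2n-1$ squares in $R(t,x_2,\ldots ,x_n)$. Consequently}
\[
p(R(x_1,\ldots ,x_n))\geq 2n .
\]

\no{\bf Proof} \ Positivity is Lemma (5.2). As a rational function on $X_R$ we have
\[
F_n=f/(x_1^dv^m)^2,
\]
and $x_1^dv^m$ is a section of $L$. So if $F_n$ were a sum of $2n-1$ squares of rational functions, then $f$ would be a sum of $2n-1$ squares of rational sections of $L$. The section $f$ has no zero on $X(R)$, and $D\cdot L^{n-1}$ is odd by (4.3). Proposition (2.1) would then provide a curve $C$ in $X_{\bar R}$ which splits $f$ and has $D\cdot C$ odd. Since $f\equiv f_0 \pmod 2$, this contradicts Proposition (4.5).

On the other hand $F_n$ is a sum of some number of squares, by Artin's theorem. This gives the inequality. $\Box$

\bigskip

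\no{\bf Remarks}

\bigskip

(i) \ The inequality (1.1) also holds for $n=1$, because $1+x^2$ is not a square. For $n=2$ the theorem says that
\[
t^3(t-y^4)^2+2(1+y^2)\bigl(t^2+(1+y^2)^2\bigr)^3
\]
is not a sum of three squares. So the result of [CEP] is included, with a proof that uses neither elliptic curves nor Hodge theory.

\bigskip

(ii) \ The proof applies to every positive $f$ which satisfies the hypothesis of Proposition (4.5). Since $2\Z_{(2)}$ is dense in $\R$, the polynomials needing at least $2n$ squares are \emph{dense} in the open cone of positive real polynomials of bidegree $(2d,2m)$.

\bigskip

(iii) \ Both features of the compactification have been used. Lemma (3.4) depends on the disjointness of the divisors $u=0$ and $v=0$, which could not be arranged on $\PP^n$. It could be arranged on $\PP^{n-1}\times \PP^1$, but there the bundle whose square contains $uv$ is trivial on $D$. It is the twist by $\OO (2)$ which gives this bundle odd degree on $D$.

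\section{Other fields}

Artin's theorem holds over $\Q$, so $F_n$ is a sum of squares of rational functions with rational coefficients. Every formally real field $k$ embeds in a real closed field, and Theorem (5.3) therefore gives $p(k(x_1,\ldots ,x_n))\geq 2n$ for all such $k$. In another direction, we can replace affine space by any real variety.

\bigskip

\no{\bf Proposition (6.1)} \ {\it If $K$ is a formally real field which is finitely generated and of transcendence degree $n$ over $R$, then $p(K)\geq 2n$.}

\bigskip

\no{\bf Proof} \ By resolution of singularities $K$ is the function field of a smooth projective variety $V$ over $R$. Since $K$ is formally real, $V$ has an $R$-point, by the Artin-Lang theorem. Let $V'\to V$ be the blow-up of this point, with exceptional divisor $E$, and let $A$ be the pull-back of a very ample divisor on $V$. The systems $|A|$ and $|A-E|$ have no base points, so neither has $|2A-E|$, and
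\[
(2A-E)^n=2^nA^n-1
\]
is odd. Now $n+1$ general sections of $2A-E$ defined over $R$ have no common zero, and they give a morphism $V'\to \PP^n$ whose degree is this odd number. Thus $K$ is an extension of odd degree of a field of rational functions $R(t,x_2,\ldots ,x_n)$.

Over the latter field the quadratic form
\[
z_1^2+\ldots +z_{2n-1}^2-F_nz_0^2
\]
is anisotropic, by Theorem (5.3). Springer's theorem ([La], VII.2.7) asserts that an anisotropic quadratic form remains anisotropic over any extension of odd degree. So $F_n$ is a sum of squares in $K$, but not a sum of $2n-1$ squares. $\Box$

\bigskip

Next let $R((y_0,\ldots ,y_n))$ be the field of fractions of the ring of formal power series in $n+1$ variables. Benoist [B2] has shown that its Pythagoras number is at most $2^n$. The standard passage to leading terms (cf. [CDLR]) gives a bound in the other direction.

\bigskip

\no{\bf Proposition (6.2)} \ {\it We have $p(R((y_0,\ldots ,y_n)))\geq 2n$.}

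\bigskip

\no{\bf Proof} \ The substitution $y_j=\xi_jy_0$, for $1\leq j\leq n$, embeds the field in $R(\xi_1,\ldots ,\xi_n)((y_0))$. The element $F_n(y_1/y_0,\ldots ,y_n/y_0)$ is a sum of squares, and its image is $F_n(\xi_1,\ldots ,\xi_n)$. In a sum of squares of Laurent series over a formally real field the terms of lowest order cannot cancel. So an expression with $2n-1$ squares would give one in $R(\xi_1,\ldots ,\xi_n)$, contrary to Theorem (5.3). $\Box$

\bigskip

The \emph{level} of a field which is not formally real is the least number $s$ such that $-1$ is a sum of $s$ squares. We need two theorems of Pfister (see [P2], Chapters 2 and 3). The level is always a power of 2; and when $s$ is a power of 2,
\begin{equation}
\Bigl(\sum_{j=1}^sa_j^2\Bigr)\Bigl(\sum_{j=1}^sb_j^2\Bigr)-\Bigl(\sum_{j=1}^sa_jb_j\Bigr)^2 \tag{6.3}
\end{equation}
is a sum of $s-1$ squares, for any elements $a_j,b_j$ of a field of characteristic not 2.

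\bigskip

\no{\bf Proposition (6.4)} \ {\it The level of the function field over $R$ of the $n$-dimensional variety $w^2+F_n=0$ is greater than $n$.}

\bigskip

\no{\bf Proof} \ Let $s$ be the level, and write $-1=\sum_{j=1}^s(a_j+b_jw)^2$ with $a_j$ and $b_j$ in $R(t,x_2,\ldots ,x_n)$. Put $b=\sum b_j^2$. Then
\[
\sum a_jb_j=0,\qquad F_n\,b=1+\sum a_j^2,
\]
and in particular $b\neq 0$. By (6.3), the element $F_nb^2=b+b\sum a_j^2$ is a sum of $2s-1$ squares. Theorem (5.3) now gives $2s-1\geq 2n$. $\Box$

\section{The Hodge classes}

We end by taking $R=\R$ and asking what kind of obstruction we have found. It does not depend only on the homotopy class of $f$ among positive sections. Indeed
\[
L=\OO (2,1)^m\otimes \OO (1,0)^e
\]
is ample and generated by its sections, so the convex cone of positive sections of $L^2$ contains sums of only $n+1$ squares, as well as the dense set of Remark (ii) in Section 5.

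\bigskip

For $n=2$ such behaviour is accounted for by the variation of the Hodge structure of the double cover, as in [CT]. For $n\geq 3$ the position is different. Choose $f$ as in Proposition (4.5) so that its zero divisor $W$ in $X_\C$ is smooth. This is possible by Bertini's theorem, because the sections in question are Zariski dense. The double cover $\pi :Y_\C\to X_\C$ is then a smooth projective variety. Since $X$ is rational and $L$ is ample, Kodaira's vanishing theorem gives
\[
H^2(Y_\C ,\OO )=H^2(X_\C ,\OO )\oplus H^2(X_\C ,L^{-1})=0 .
\]
So every element of $H_2(Y(\C );\Z )$ is a Hodge class.

By the Lefschetz hyperplane theorem the map $H_2(W(\C );\Z )\to H_2(X(\C );\Z )$ is surjective. It factors through $H_2(Y(\C );\Z )$, because $W$ lifts to the cover. Hence there is a class $\beta$ in $H_2(Y(\C );\Z )$ which maps to the class of a fibre of $X\to \PP^{n-1}$, and for this class
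\[
\pi^*D\cdot \beta =1 .
\]
But a curve in $Y_\C$ either has degree 2 over its image, or else maps birationally to a curve which splits $f$. In both cases its intersection number with $\pi^*D$ is even, by Proposition (4.5). We record the conclusion.

\bigskip

\no{\bf Proposition (7.1)} \ {\it For $n\geq 3$ and $f$ as above, $\beta$ is an integral Hodge class on $Y_\C$ which is not the class of an algebraic cycle.}

\bigskip

Thus a curve of odd degree, which a representation by $2n-1$ squares would supply, is permitted both by the homology of the double cover and by its Hodge structure. What excludes it is a failure of the integral Hodge conjecture, of the kind discovered by Koll\'ar [Ko].

\section*{References}

\begin{enumerate}

\item[{[A]}] E. Artin, \ \"Uber die Zerlegung definiter Funktionen in Quadrate. \ {\it Abh. Math. Sem. Univ. Hamburg} {\bf 5} (1927), 100--115.

\item[{[B1]}] O. Benoist, \ On Hilbert's 17th problem in low degree. \ {\it Algebra Number Theory} {\bf 11} (2017), 929--959.

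\item[{[B2]}] O. Benoist, \ Sums of squares in function fields over Henselian local fields. \ {\it Math. Ann.} {\bf 376} (2020), 683--692.

\item[{[C]}] J.W.S. Cassels, \ On the representation of rational functions as sums of squares. \ {\it Acta Arith.} {\bf 9} (1964), 79--82.

\item[{[CDLR]}] M.D. Choi, Z.D. Dai, T.Y. Lam, and B. Reznick, \ The Pythagoras number of some affine algebras and local algebras. \ {\it J. Reine Angew. Math.} {\bf 336} (1982), 45--82.

\item[{[CEP]}] J.W.S. Cassels, W.J. Ellison, and A. Pfister, \ On sums of squares and on elliptic curves over function fields. \ {\it J. Number Theory} {\bf 3} (1971), 125--149.

\item[{[CT]}] J.-L. Colliot-Th\'el\`ene, \ The Noether-Lefschetz theorem and sums of 4 squares in the rational function field $\R (x,y)$. \ {\it Compositio Math.} {\bf 86} (1993), 235--243.

\item[{[F]}] W. Fulton, \ {\it Intersection Theory.} \ Second edition, Springer, Berlin, 1998.

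\item[{[G]}] D. Grimm, \ Lower bounds for Pythagoras numbers of function fields. \ {\it Comment. Math. Helv.} {\bf 90} (2015), 365--375.

\item[{[Kl]}] S.L. Kleiman, \ The transversality of a general translate. \ {\it Compositio Math.} {\bf 28} (1974), 287--297.

\item[{[Ko]}] J. Koll\'ar, \ in Trento examples. \ {\it Classification of Irregular Varieties}, Lecture Notes in Math. {\bf 1515}, Springer, Berlin, 1992, 134--139.

\item[{[La]}] T.Y. Lam, \ {\it Introduction to Quadratic Forms over Fields.} \ Amer. Math. Soc., 2005.

\item[{[Ln]}] S. Lang, \ On quasi algebraic closure. \ {\it Annals of Math.} {\bf 55} (1952), 373--390.

\item[{[P1]}] A. Pfister, \ Zur Darstellung definiter Funktionen als Summe von Quadraten. \ {\it Invent. Math.} {\bf 4} (1967), 229--237.

\item[{[P2]}] A. Pfister, \ {\it Quadratic Forms with Applications to Algebraic Geometry and Topology.} \ London Math. Soc. Lecture Notes {\bf 217}, Cambridge Univ. Press, 1995.

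\item[{[T]}] B. Totaro, \ On the integral Hodge and Tate conjectures over a number field. \ {\it Forum Math. Sigma} {\bf 1} (2013), e4.

\end{enumerate}

\end{document}
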